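\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\za}{\multimap}
\newcommand{\te}{\otimes}
\newcommand{\hb}{\hbar}
\newcommand{\A}{{\cal A}}
\newcommand{\B}{{\cal B}}
\newcommand{\V}{{\cal V}}
\newcommand{\D}{{\cal D}}
\newcommand{\id}{{\rm id}}
\newcommand{\Ad}{{\rm Ad}\,}
\newcommand{\Exp}{{\rm Exp}}
\newcommand{\Rep}{{\rm Rep}\,}
\newcommand{\SL}{SL_b^+(2,\R)}
\newcommand{\dow}{\noindent{\bf Proof: }}
\newcommand{\qed}{\hfill$\Box$\medskip}
\newtheorem{defi}{Definition}[section]
\newtheorem{tw}[defi]{Theorem}
\newtheorem{lem}[defi]{Lemma}
\newtheorem{stw}[defi]{Proposition}
\newtheorem{fakt}[defi]{Corollary}

\title{Unitary representations of the quantum $SL^+(2,\R)$ group\\ and of the Virasoro net}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
For every central charge $c>25$ we prove that the braided tensor category of all representations of the Virasoro conformal net is equivalent to the category of all unitary representations of the quantum $SL^+(2,\R)$ group. This quantum group is the double of the positive quantum ``ax+b'' group divided by its centre. As consequences we obtain its unitary dual, conjectured by Maz\'a\v{c}, and the Virasoro fusion rule predicted by Ponsot and Teschner. The equivalence is given by a formula in which the quantum exponential function is applied to selfadjoint screening operators.

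{\bf keywords:} quantum group, modular double, conformal net

{\bf MSC-class:} 46L67 (Primary), 20G42, 17B68, 81T05 (Secondary).
\end{abstract}

\section{Introduction}

The quantum ``ax+b'' group of Woronowicz and Zakrzewski \cite{WZ} is the building block for a quantum $SL(2,\R)$ with $|q|=1$. Rowicka-Kudlicka \cite{Row} classified its unitary representations and showed that they are labelled by the group itself. The next step is the double group construction. Applied to the positive part of the ``ax+b'' group it leads to the quantum group $\SL$ \cite{PT1,Ip,DSSV,Maz}, whose dual is Faddeev's modular double \cite{Fad}.

Much of the interest in $\SL$ comes from a discovery of Ponsot and Teschner \cite{PT1,PT2}. Its principal series representations are tensored by the rules which physicists find for the unitary Virasoro modules $L(c,h)$ with
\[ c=1+6(b+b^{-1})^2,\qquad h\geq (c-1)/24 .\]
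The product of unitary Virasoro representations is defined by Connes fusion, or equivalently by composing sectors of the Virasoro net. One therefore expects an equivalence of tensor categories of Kazhdan--Lusztig type. The expected picture is sketched in \cite[Section 7.2]{Tes2}, and in the recent paper \cite{Maz} the correspondence is still described as heuristic. An algebraic analogue is known \cite{Kos}, but it concerns degenerate modules. Maz\'a\v{c} \cite{Maz} constructed a complementary series of $\SL$ and conjectured that the two series and the trivial representation exhaust the unitary dual.

We settle both problems for $0<b<1$, that is, for all $c>25$. Our main result, Theorem \ref{main}, is a unitary equivalence of braided tensor categories
\[ \Rep \SL\ \simeq\ \Rep {\rm Vir}_c .\]
On each side all representations on separable Hilbert spaces are allowed. The equivalence carries information both ways. From the Virasoro side we get the unitary dual of $\SL$. From the quantum group side we get the fusion rule
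\[ L(c,h_1)\boxtimes L(c,h_2)\simeq\int^{\oplus}_{h\geq (c-1)/24}L(c,h)\,dh
\qquad \Big(h_1>0,\ h_2\geq \frac{c-1}{24}\Big).\]
The values $c\leq 25$ are not treated.

Several ideas in the proof come from the physics literature. That the Virasoro algebra is the kernel of a screening operator is familiar from free field theory \cite{Fel}. Quantum groups are extracted from screening operators in \cite{GS,BLZ}. Teschner \cite{Tes1} regarded screening charges of intervals as positive operators obeying Weyl relations, and added them with the quantum dilogarithm. Here we construct selfadjoint screening operators with these properties, prove the kernel statement for local von Neumann algebras, and use it to build the equivalence.

Section \ref{not} contains the notation and the quoted results. In Section \ref{hs} we describe $\SL$ on the Hilbert space level. In Section \ref{scr} we construct the screening operators. The equivalence is proven in Section \ref{ost}.

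\section{Notation}
\label{not}

Hilbert spaces are separable and scalar products are linear in the second variable. When the legs are clear we omit tensor signs, writing $SK$ for $S\te K$ and $E$ for $1\te E$. We fix
\[ 0<b<1,\qquad \hb=2\pi b^2,\qquad Q=b+b^{-1},\qquad c=1+6Q^2 .\]

Positive operators are selfadjoint, and {\em strictly positive} ones have trivial kernel. {\em Sums of positive operators are always form sums.} Such sums are associative and are respected by unitary conjugation and by direct integrals. Limits of positive operators are taken in the strong resolvent sense.

For strictly positive $X,Y$ the Zakrzewski relation $X\za Y$ means
\[ X^{it}YX^{-it}=e^{\hb t}Y\qquad (t\in\R).\]
We then put $[XY]=e^{\log X+\log Y}$, $X/Y=e^{\log X-\log Y}$ and $Y/X=(X/Y)^{-1}$. If there are kernels, $X\za Y$ means that the support of each operator commutes with the other operator and that the relation holds on the intersection of the supports.

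We write $g$ for Woronowicz's quantum exponential function $F_\hb$ on $[0,\infty)$. Thus $g(0)=1$ and
\[ g(e^x)=e^{-i\psi(x)},\qquad
\psi(x)=\frac1{2\pi}\int_\R\frac{\log(1+e^{y/b^2})}{1+e^{y-x}}\,dy .\]
Differentiation shows that $\hb\psi''$ is the convolution of $(1+e^{-y/b^2})^{-1}$ with a probability density, so it increases from $0$ to $1$. The following facts can be found in \cite{Wor,FKV}. The function $z\mapsto g(e^z)$ is meromorphic. It has no zeros or poles for $|{\rm Im}\,z|<\pi bQ$, a simple zero at $i\pi bQ$ and a simple pole at $-i\pi bQ$. It tends to $1$ as ${\rm Re}\,z\to-\infty$, uniformly in closed substrips, and
\begin{equation}\label{fe}
\begin{gathered}
\overline{g(e^z)}\,g(e^{\bar z})=1,\qquad g(e^{z+i\hb/2})=(1+e^z)\,g(e^{z-i\hb/2}),\\
g(e^z)g(e^{-z})={\rm const}\cdot e^{-iz^2/2\hb}.
\end{gathered}
\end{equation}
Hence
\[ G_p(e^x)=g(e^{x+2\pi bp})\,g(e^{x-2\pi bp}),\qquad |{\rm Im}\,p|<Q/2,\]
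is a bounded function of $x$ with bounded inverse, and depends holomorphically on $p$ in the supremum norm. It has modulus one for $p$ in
\[ \Sigma=\R\cup i(-Q/2,Q/2).\]

We identify $S^1$ with $\R\cup\{\infty\}$. The letter $O$ denotes a nonempty, nondense open arc, and $O'$ is the interior of its complement. The letters $I,J$ denote bounded open intervals of $\R$, and $I>J$ means that $I$ lies to the right of $J$. Unions of adjacent intervals include the common endpoint.

Let $\V={\rm Vir}_c$ be the Virasoro net on its vacuum Hilbert space $H$, with vacuum $\Omega$. The algebra $\V(O)$ is generated by the projective unitaries $U(\gamma)$, where $\gamma$ is a diffeomorphism supported in $O$. We use additivity, Haag duality and the Reeh--Schlieder and Bisognano--Wichmann properties \cite{GF,Car}. A {\em representation} $\pi$ is a compatible family of normal unital representations $\pi_O$ of the algebras $\V(O)$. We need three known facts.

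\medskip
(V1) \cite{DFK,Hen,Gui} Let $\cal G$ be the group of pairs $(\gamma,w)$, where $\gamma$ is in the universal cover of ${\rm Diff}_+(S^1)$ and $w$ is a unitary representing $U(\gamma)$. It is generated by the pairs with $\gamma$ supported in some arc $O$. Every $\pi$ defines a continuous unitary representation $U_\pi$ of $\cal G$ with $U_\pi(\gamma,w)=\pi_O(w)$ for these pairs. Rotations act as $e^{itL_0}$, and $L_0\geq0$ \cite{Wei1}.

(V2) An irreducible representation is determined by $h=\min{\rm Sp}\,L_0$. It integrates $L(c,h)$ and is denoted by $\pi_h$ \cite[Proposition 2.1]{Car}. Every representation is a direct integral of irreducible ones \cite[Proposition 56]{KLM}.

(V3) A representation on $H\te L$ is {\em localized} in $I$ if $\pi_{I'}(a)=a\te1$. Then $\pi_J$ maps $\V(J)$ into $\V(J)\te B(L)$ for $J\supset I$. Fix $I_0=(1,2)$. Every representation is equivalent to one localized in $I_0$. The product of two such representations is the representation localized in $I_0$ with
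\[ (\pi_1\boxtimes\pi_2)_J=(\pi_{1,J}\te\id)\,\pi_{2,J}\qquad (J\supset I_0).\]
The product of intertwiners is $t_1\cdot(\pi_{1,I_0}\te\id)(t_2)$. The braiding is the natural family of unitaries which equals the flip of $L_1\te L_2$ when $\pi_1$ is localized to the right of $\pi_2$. For $L=\C$ these are the usual definitions \cite{GF}. The general case reduces to this one because $\V(I)$ is a type III factor. The result agrees with Connes fusion \cite{Gui}.

\section{Quantum $SL^+(2,\R)$ on Hilbert space level}
\label{hs}

\begin{lem}\label{sum}
If $X\za Y$ are strictly positive, then
\begin{gather}
g(Y)g(X)=g(X)\,g([XY])\,g(Y),\label{pent}\\
X+Y=g(X/Y)^*\,Y\,g(X/Y)=g(Y/X)\,X\,g(Y/X)^*,\label{plus}\\
g(X+Y)=g(X)g(Y).\label{exp}
\end{gather}
\end{lem}
\dow
For $\hb<\pi$ this is due to Woronowicz \cite{Wor}. The pentagon relation (\ref{pent}) holds for all $\hb>0$ \cite{FKV,Gon}. To check (\ref{plus}) for form sums we may assume that $X/Y=e^x$ and $Y=e^{\hb D}$ on $L^2(\R)$, where $D=i\,d/dx$. Then $X=e^{ix^2/2\hb}Ye^{-ix^2/2\hb}$. The domain of $Y^{1/2}$ is the Hardy space of the strip $0<y<\hb/2$, and $Y^{1/2}\xi=\xi(\cdot+i\hb/2)$. In this strip $|g(e^{x+iy})|$ is comparable with $1+e^{xy/\hb}$. So the domain of $Y^{1/2}g(e^x)$ is the intersection of the domains of $X^{1/2}$ and $Y^{1/2}$. The forms agree because $|g(e^{x+i\hb/2})|^2=1+e^x$. The second equality in (\ref{plus}) follows from the last formula in (\ref{fe}). Finally (\ref{exp}) follows from (\ref{plus}) and from (\ref{pent}) for the pair $X/Y\za Y$.
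\qed

Formula (\ref{exp}) clearly extends to operators with kernels. By (\ref{plus}) the sum depends continuously on a strictly positive pair $X\za Y$. Also $X+\lambda Y\to X$ and $\lambda X+Y\to Y$ as $\lambda\to0$.

\begin{defi}[Unitary representation]\label{triple}
A unitary representation of $\SL$ on $L$, or briefly a {\em triple}, consists of positive operators $K,E,F$ on $L$ such that $K$ is strictly positive, $K\za E$, $K^{-1}\za F$ and
\[ g(F)^*(E+K^{-1})\,g(F)=E+K .\]
Morphisms are bounded operators intertwining $K$, $E$ and $F$.
\end{defi}
Conjugating by $K^{it}$ we get the equivalent form
\begin{equation}\label{dr}
g(\lambda F)^*(E+\lambda K^{-1})\,g(\lambda F)=E+\lambda K\qquad(\lambda>0).
\end{equation}
Here $\lambda$ may be replaced by a strictly positive operator acting on another leg. The formal first order term in $\lambda$ is $[E,F]=(q-q^{-1})(K-K^{-1})$ with $q=e^{i\hb/2}$.

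Definition \ref{triple} is the double group construction written out. As in \cite{Row}, with the reflection operator omitted, representations of the positive quantum ``ax+b'' group are pairs $K\za E$. Their tensor product is $(KK',E+KE')$. By selfduality a representation of the dual group is a family of unitaries
\[ e^{\frac i\hb\log\tilde K\te\log K'}g(F\te E'),\qquad \tilde K^{-1}\za F,\]
indexed by the pairs $(K',E')$. The two form a representation of the double when these unitaries turn the tensor product into the opposite one. Dividing by the centre means putting $\tilde K=K$, and the condition then becomes (\ref{dr}). Only Definition \ref{triple} is used below.

\begin{stw}
For two triples $L_1,L_2$ the operators
\[ K=K_1K_2,\qquad E=E_1+K_1E_2,\qquad F=F_1K_2^{-1}+F_2 \]
form a triple on $L_1\te L_2$.
\end{stw}
\dow
By (\ref{exp}), $g(F)=g(F_1K_2^{-1})g(F_2)$. The first factor commutes with $K_1E_2$ and, by (\ref{dr}), turns $E_1+K_1^{-1}K_2^{-1}$ into $E_1+K_1K_2^{-1}$. The second commutes with $E_1$ and turns $K_1(E_2+K_2^{-1})$ into $K_1(E_2+K_2)$.
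\qed

This product is associative and its unit is the trivial triple $(1,0,0)$ on $\C$. We denote the resulting tensor category by $\Rep\SL$.

For $p\in\Sigma$ let $P_p$ be $L^2(\R)$ with the operators
\[ K=e^x,\qquad E=e^{\hb D},\qquad F_p=G_p(K)\,(K^{-1}/E)\,G_p(K)^* .\]
Real $p$ give the principal series \cite{PT2} and imaginary $p\ne0$ give the complementary series \cite{Maz}. Note that $P_p=P_{-p}$.

\begin{stw}\label{Pp}
$P_p$ is an irreducible triple, and for $\lambda>0$
\begin{equation}\label{four}
g(\lambda F_p)=g(\lambda K^{-1}/E)\;G_p(\lambda E^{-1})\;g(\lambda K/E).
\end{equation}
\end{stw}
\dow
Conjugate $g(\lambda K^{-1}/E)$ by the two factors of $G_p(K)$ in turn, using (\ref{pent}) and the relations $K^{-1}/E\za K$ and $E^{-1}\za K$. This gives (\ref{four}), a factorization which goes back to \cite{Fad}. By (\ref{plus}),
\[ E+K^{-1}=g(K^{-1}/E)\,E\,g(K^{-1}/E)^*,\qquad E+K=g(K/E)^*E\,g(K/E).\]
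The middle factor in (\ref{four}) commutes with $E$, so $P_p$ is a triple. The pair $K,E$ is already irreducible.
\qed

\begin{lem}\label{almost}
There are unit vectors $\zeta_p\in P_p$ such that, as $p\to iQ/2$ in $\Sigma$, we have $\|Y\zeta_p-\zeta_p\|\to0$ for each of the operators $Y=K^{it}$, $(K+E)^{it}$ and $g(\lambda F_p)$.
\end{lem}
\dow
Write $2\pi bp=i(\pi bQ-\varepsilon)$ and rescale the variable so that $K=e^{\varepsilon x}$ and $E=e^{\hb D/\varepsilon}$. Take $\zeta_p=\zeta=\pi^{-1/2}(x+i)^{-1}$. It lies in the subspace $D<0$, and $\bar\zeta$ lies in the subspace $D>0$. Clearly $K^{it}\zeta\to\zeta$.

The operators $E/K$ and $K^{-1}/E$ are conjugate to $E$ and $E^{-1}$ by the unitaries $e^{\pm i\varepsilon^2x^2/2\hb}$, which tend strongly to $1$. Hence $g(E/K)\zeta\to\zeta$ and $g(\lambda K^{-1}/E)\bar\zeta\to\bar\zeta$. The first limit and $K+E=g(E/K)Kg(E/K)^*$ give the claim for $K+E$. Because of the zero and the pole of $g$ at $\pm i\pi bQ$, the function $G_p(e^{\varepsilon x})$ tends pointwise to a multiple of $(x-i)/(x+i)$. So $G_p(K)^*\zeta$ tends to a multiple of $\bar\zeta$, and the second limit gives the claim for $F_p$.
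\qed

The next result is used only in Corollary \ref{fus}. For real $p_1$ it is the theorem of Ponsot and Teschner \cite{PT2,NT}. We check it in our conventions.

\begin{stw}\label{PT}
If $p_1\in\Sigma$ and $p_2\in\R$, then $P_{p_1}\te P_{p_2}\simeq\int^\oplus_{[0,\infty)}P_p\,dp$.
\end{stw}
\dow
For real $p$, formula (\ref{plus}) gives $F_p=K^{-1}/E+2\cosh(2\pi bp)E^{-1}+K/E$. Let first $p_1$ be real, and put $s_j=2\pi bp_j$, $e^x=E_1E_2^{-1}$ and $e^y=K_2$. Then $e^x\za e^y$, and both commute with $K=K_1K_2$ and with $E_1$. By (\ref{plus}), $\Ad g((K_1E_2)/E_1)$ fixes $K$, sends $E$ to $E_1$ and sends $F$ to $K^{-1}/E_1+CE_1^{-1}+K/E_1$, where
\[ C=e^{x-y}+2\cosh s_2\,e^x+e^{x+y}+2\cosh s_1\,e^{-y}+e^{-x-y}.\]
Again by (\ref{plus}), $\Ad\big(G_{p_1}(e^x)^{-1}g(e^{y+s_2})^*\big)$ sends $C$ to $2\cosh(x-s_2)+e^{-x-y}$. This operator has simple Lebesgue spectrum $[2,\infty)$ \cite{Kas,TF}, which proves the claim for real $p_1$. The intertwiner depends on $p_1$ only through $G_{p_1}(e^x)^{-1}$, and $g(\lambda F)$ is holomorphic in $p_1$ by (\ref{four}). So the claim extends to $p_1\in\Sigma$.
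\qed

\section{The Virasoro net and the screening operators}
\label{scr}

Let $\phi$ be the chiral boson on its Fock space, normalized by
\[ \langle\Omega,\phi(x)\phi(y)\Omega\rangle=-2b^2\log(i(x-y)+0).\]
It is smeared with test functions of integral zero. For a real smooth function $\mu$ on $S^1$ the Weyl operator $W(\mu)$ satisfies $W(\mu)^*\phi(f)W(\mu)=\phi(f)+\int f\mu$. The current algebra $\A(I)$ is generated by the $W(\mu)$ with $\mu$ supported in $I$. By Haag duality it is the commutant of the $W(\mu)$ with $\mu$ constant on $I$. Diffeomorphisms act on $\phi$ by change of variable, through a projective representation $U_1$ of central charge $1$. For a compactly supported diffeomorphism $\gamma$ of $\R$ put $U(\gamma)=U_1(\gamma)W((1+b^2)\log\gamma')^*$, so that
\begin{equation}\label{cov}
U(\gamma)\phi(x)U(\gamma)^*=\phi(\gamma x)+(1+b^2)\log\gamma'(x).
\end{equation}
These operators generate a subnet $\V(I)\subset\A(I)$. On the subspace which it generates from $\Omega$, this subnet is the restriction of ${\rm Vir}_c$ to $\R$ \cite{BSM}. The next lemma allows us to identify $H$ with the Fock space.

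\begin{lem}\label{cyc}
$\Omega$ is cyclic for $\bigcup_I\V(I)$ in the Fock space, and $\V(I)'\cap\A(I)=\C$.
\end{lem}
\dow
Use the angle $\theta$ with $x=-\cot(\theta/2)$. Let $\alpha_n$ be the current modes, with $[\alpha_m,\alpha_n]=m\delta_{m,-n}$ and $\alpha_0=0$. Let $l_n$ be the Virasoro modes of $U_1$ and let ${\cal F}$ be the span of the eigenvectors of $l_0$. For $n\geq1$ the vector field $(e^{-in\theta}-1)\partial_\theta$ vanishes at $\infty$, and its generator in the representation $U$ is
\[ M_n=\tilde l_{-n}-l_0+2i\kappa\sum_{0<k<n}\alpha_{-k},\qquad
\tilde l_m=l_m+i\kappa(m+1)\alpha_m ,\]
where $\kappa^2=Q^2/2$. Let $e$ be the projection onto the cyclic subspace. It commutes with the $U(\gamma)$ and with translations and dilations. Each of our fields is the sum of an affine field and a rational field which tends to $0$ as $x\to\infty$. Cutting off the latter and passing to the limit, we get
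\begin{equation}\label{weak}
\langle e\xi,M_n\eta\rangle=\langle M_n^*\xi,e\eta\rangle\qquad(\xi,\eta\in{\cal F}).
\end{equation}

The $\tilde l_m$ satisfy the Virasoro relations with central charge $c$, and $\tilde l_{-1}\Omega=0$. For $c>1$ the Verma module $M(c,1)$ and the quotient $M(c,0)/M(c,1)$ are irreducible. So $\Omega$ generates a copy of the second module, and modulo this copy $v=\alpha_{-1}\Omega$ generates the first. Their graded dimensions add up to that of ${\cal F}$. Since $M_n-\tilde l_{-n}$ raises the degree by less than $n$, induction shows that $\Omega$ and $v$ generate ${\cal F}$ under the operators $M_n$.

Put $v'=(1-e)v$. We have $M_n^*v\in-v+\C\Omega$. By (\ref{weak}) the functional $\ell'=\langle v',\cdot\rangle$ satisfies $\ell'\circ M_n=-\ell'$ and $\ell'(\Omega)=0$. These conditions determine it up to a factor. Now put $A=-2i\kappa\sum_{k>0}\alpha_k/k$. Conjugation by $e^A$ subtracts $2i\kappa$ from each $\alpha_{-k}$, $k>0$, and substitution gives $e^AM_ne^{-A}=\tilde l_{-n}-l_0$ on ${\cal F}$. Hence $\ell=\langle v,e^A\,\cdot\,\rangle$ satisfies the same conditions. For $k\geq2$ we have $\ell(\alpha_{-k}v)=-2i\kappa$, and these vectors are orthogonal with squared norms $k$. Since $\sum1/k=\infty$, the functional $\ell$ is unbounded. Therefore $v'=0$, and (\ref{weak}) gives $e=1$.

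For the second statement we follow Weiner \cite{Wei2}. Let $T$ and $L_n$ be the stress tensor and the modes of $L(c,0)$. Let $a\in\V(I)'\cap\A(I)$. Then $\langle T(\bar f)\xi,a\eta\rangle=\langle\xi,aT(f)\eta\rangle$ for finite energy vectors $\xi,\eta$, if $f$ vanishes near $\infty$ and near the endpoints of $I$. Both sides are continuous in the $H^{3/2}$ norm of $f$. A smooth field vanishing at the three points is the weak $H^{3/2}$ limit of its cutoffs, so the identity holds for such fields too. For each $n\geq2$ one of them gives an operator $N_n\in L_{-n}+{\rm span}(L_{-1},L_0,L_1)$. We have $N_n^*\Omega=0$, so $a\Omega$ is orthogonal to the ranges of all $N_n$. The $N_n$ generate $L(c,0)$ from $\Omega$. Hence $a\Omega\in\C\Omega$ and $a$ is a scalar.
\qed

Fix a bounded interval $\Lambda$. For the time being all intervals have closure in $\Lambda$ and all $\gamma$ are supported in $\Lambda$. The operator $S_I$ below is the screening charge $\int_I:\!e^{\phi(x)}\!:dx$.

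\begin{stw}\label{screen}
There are von Neumann algebras $\B(I)\supset\A(I)$, increasing with $I$, a continuous one-parameter automorphism group $\beta$ acting on all of them, and strictly positive operators $S_I$ affiliated with $\B(I)$, such that:
\begin{enumerate}
\item[{\rm(S1)}] $\A(I)$ is the fixed point algebra of $\beta$ in $\B(I)$, and $\B(I)$ commutes with $\A(J)$ if $I\cap J=\emptyset$;
\item[{\rm(S2)}] $\beta_t(S_I)=e^{\hb t}S_I$ and $U(\gamma)S_IU(\gamma)^*=S_{\gamma I}$;
\item[{\rm(S3)}] on $\B(I)$, $\Ad S_J^{it}$ equals $\beta_t$ if $J>I$ and $\beta_{-t}$ if $J<I$;
\item[{\rm(S4)}] $S_{I\cup J}=S_I+S_J$ for adjacent intervals.
\end{enumerate}
\end{stw}
In particular $S_J\za S_I$ for $J>I$. Thus (S4) has the form of the comultiplication of the quantum ``ax+b'' group.

\medskip
\dow
{\em The algebras.} Choose a real test function $f_0$ of integral $1$ supported to the right of $\bar\Lambda$. For $f$ supported in $\Lambda$ we now write $\phi(f)$ for $\phi(f-f_0\int f)$. Then $W(\mu)$ shifts $\phi$ by $\tilde\mu=\mu-\int\mu f_0$. Put
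\[ \B(I)=\{W(\mu):\tilde\mu=0\mbox{ on }I\}',\qquad \beta_t=\Ad W(t\mu_0)^*,\]
where $\tilde\mu_0=\hb$ on $\Lambda$. Then (S1) follows from Haag duality.

Let $X$ be any strictly positive operator affiliated with $\B(J)$ such that $\beta_t(X)=e^{\hb t}X$. Take a real $f$ of integral $1$ supported in $J$. By (S1) the unitary $X^{it}e^{-it\phi(f)}$ belongs to $\A(J)$. Moreover $e^{it\phi(f)}=W(\mu)$, where $\tilde\mu$ equals $-\hb t$ to the left of $J$ and $\hb t$ to the right of $J$, within $\Lambda$. Hence every such $X$ satisfies (S3).

{\em The quadratic form.} Let $\D$ be the span of the vectors $U(\gamma)W(\mu)\Omega$. It is invariant under all $U(\gamma)$ and $W(\mu)$. Each spanning vector is a multiple of the exponential of a linear plus a quadratic form in creation operators applied to $\Omega$, with rapidly decreasing coefficients \cite{Seg}. For two such vectors $\xi,\eta$ and real $f$, Wick's formula therefore gives
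\[ \langle\xi,e^{\phi(f)}\eta\rangle=\langle\xi,\eta\rangle
\exp\Big(\int mf+\iint\big(r(x,y)-b^2\log|x-y|\big)f(x)f(y)\,dx\,dy\Big)\]
with smooth $m$ and $r$. So the limit
\[ v_x(\xi,\eta)=\lim_n\ \exp\Big(b^2\iint f_n(y)f_n(z)\log|y-z|\,dy\,dz\Big)\,\langle\xi,e^{\phi(f_n)}\eta\rangle\]
exists, and is the same, for all sequences of smooth probability densities $f_n$ with supports shrinking to $x$. It is a nonzero positive form on $\D$, smooth in $x$. Conjugation by $W(\mu)$ multiplies it by $e^{\tilde\mu(x)}$. Pushing $f_n$ forward by $\gamma$ adds $\log\gamma'(x)+o(1)$ to the double integral, so (\ref{cov}) gives
\[ v_x(\xi,\eta)=\gamma'(x)\,v_{\gamma x}(U(\gamma)\xi,U(\gamma)\eta).\]
Thus $U(\gamma)$ carries the form $s_I=\int_Iv_x\,dx$ to $s_{\gamma I}$.

{\em The symmetric operator.} The one-particle vector $\phi(t)\Omega$ is holomorphic for ${\rm Im}\,t>0$. Near $\Lambda$ its squared norm is $-2b^2\log{\rm Im}\,t+O(1)$. Write $\Exp$ for exponential vectors and put
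\[ \Psi(t)=N(t)\,\Exp(\phi(t)\Omega),\qquad
N(t)={\rm const}\cdot\exp\Big(2b^2\int f_0(y)\log(y-t)\,dy\Big).\]
With a suitable positive constant, $\langle\xi,\Psi(t)\rangle$ has the continuous boundary value $v_x(\xi,\Omega)$ for every $\xi\in\D$. We have $\|\Psi(t)\|=O(({\rm Im}\,t)^{-b^2})$. Since $b<1$, a primitive $\Xi$ of $\Psi$ extends norm continuously to $\Lambda$. Integration by parts gives $s_I(\xi,W(\mu)\Omega)=\langle\xi,S^0_IW(\mu)\Omega\rangle$, where
\begin{equation}\label{S0}
S_I^0W(\mu)\Omega=W(\mu)\Big(e^{\tilde\mu}\,\Xi\,\Big|_{\partial I}-\int_I(e^{\tilde\mu})'\,\Xi\,dx\Big).
\end{equation}
By covariance under the $U(\gamma)$, the form $s_I$ comes from a nonnegative symmetric operator $S_I^0$ defined on all of $\D$.

{\em The selfadjoint extension.} The Friedrichs extensions $\hat S_I$ of the operators $S^0_I$ inherit their symmetries. So $\hat S_I$ is affiliated with $\B(I)$ and satisfies (S2). Its kernel projection then lies in $\A(I)\cap\V(I)'$, and is $0$ by Lemma \ref{cyc}.

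For a finite partition $\cal P$ of $I$ into intervals let $S_I^{\cal P}=\sum_{J\in\cal P}\hat S_J$. This is a strictly positive extension of $S_I^0$. The Friedrichs extension is the largest positive extension, so $S_I^{\cal P}$ decreases when $\cal P$ is refined. The operators $(1+S_I^{\cal P})^{-1}$ therefore increase to an injective limit, which we write as $(1+S_I)^{-1}$. The positive operator $S_I$ extends $S_I^0$, is affiliated with $\B(I)$ and satisfies (S2). As before it is strictly positive, and hence satisfies (S3).

For adjacent $J>I$ we have $S_J^{\cal P}\za S_I^{{\cal P}'}$, and the sum of these operators is $S_{I\cup J}^{{\cal P}\cup{\cal P}'}$. Partitions of this form are cofinal. So (S4) follows from the continuity of the sum noted after Lemma \ref{sum}.
\qed

\begin{stw}\label{ker}
$\V(I)$ consists of those elements of $\A(I)$ which commute with $S_I$.
\end{stw}
\dow
Let $\cal C$ be the algebra of these elements. By (S2) it contains $\V(I)$. Fix $a\in\cal C$ and put $\sigma(\mu)=\langle W(\mu)\Omega,aW(\mu)\Omega\rangle$. This function extends holomorphically to complex $\mu\in H^{1/2}(S^1)$ by
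\[ \sigma(\bar k+l)=e^{-\langle k,l\rangle}\langle\Exp\,k,\,a\,\Exp\,l\rangle ,\]
where a one-particle vector $l$ is identified with the function $\langle\Omega,\phi(x)l\rangle$. Since $a\in\A(I)$, the value $\sigma(\mu)$ depends only on $\mu|_I$ modulo constants. This is clear for real $\mu$ and follows in general by analytic continuation. So for $y\in\R\setminus\bar I$ the function
\[ \Theta(t)=\sigma\big(-2\log(\cdot-y)-2b^2\log(\cdot-t)\big)\]
is holomorphic on the Riemann sphere with $\bar I$ removed.

Choose a real $\mu$ with $e^{\tilde\mu(x)}N(x)=(x-y)^{-2}$ near $\bar I$, and put $\eta=W(\mu)\Omega$. By (\ref{S0}) and Cauchy's theorem,
\[ S_I\eta=\int_{C_+}(t-y)^{-2}\,W(\mu)\,\Exp(\phi(t)\Omega)\,dt ,\]
where $C_+$ joins the endpoints of $I$ in the upper half-plane. On $I$ the function corresponding to $\phi(t)\Omega$ is $\log N-2b^2\log(\cdot-t)$, up to a constant. Hence for ${\rm Im}\,t>0$
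\[ \langle\eta,aW(\mu)\Exp(\phi(t)\Omega)\rangle=\Theta(t),\qquad
\langle W(\mu)\Exp(\phi(t)\Omega),a\eta\rangle=\Theta(\bar t).\]
The equality $\langle\eta,aS_I\eta\rangle=\langle S_I\eta,a\eta\rangle$ now says that $(t-y)^{-2}\Theta(t)$ has integral zero along the closed contour formed by $C_+$ and its mirror image.

The last display also gives $\Theta(t)=O(|{\rm Im}\,t|^{-b^2})$ near $\bar I$. By the mean value property on discs, $\Theta(t)=O({\rm dist}(t,\bar I)^{-b^2})$. So the contour can be moved off the endpoints. The integrand is $O(t^{-2})$ at infinity. Therefore its residue at $y$ vanishes, that is, $\Theta'(y)=0$. Consequently
\[ \frac d{dy}\,\sigma\big(-2(1+b^2)\log|\cdot-y|\big)=\frac{1+b^2}{b^2}\,\Theta'(y)=0 .\]
Letting $y\to\pm\infty$ we see that this function of $y$ equals $\sigma(0)$.

Let $m$ be a M\"obius transformation preserving $I$, and choose $\gamma$ equal to $m$ near $\bar I$. If $m\neq\id$, then $\log m'={\rm const}-2\log|\cdot-y|$, where $y$ is the pole of $m$. Since $\Ad U_1(m)$ preserves the vacuum state, we have shown that
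\[ \langle\Omega,U(\gamma)aU(\gamma)^*\Omega\rangle=\sigma((1+b^2)\log m')=\langle\Omega,a\Omega\rangle\qquad(a\in{\cal C}).\]
By (S2), $\Ad U(\gamma)$ is an automorphism of $\cal C$. It is thus implemented by the unitary $a\Omega\mapsto U(\gamma)aU(\gamma)^*\Omega$. On the dense subspace $\V(I)\Omega$ this unitary agrees with $U(m)$. The unitaries $U(m)$ form the modular group of $\V(I)'$. So the subalgebra ${\cal C}'\subset\V(I)'$ is invariant under the modular group. It contains $\A(I)'$, so $\Omega$ is cyclic for it. Takesaki's theorem \cite[Theorem IX.4.2]{Tak} gives ${\cal C}'=\V(I)'$.
\qed

For an interval $I$ with halves $I_1>I_2$ put $Z_I=S_{I_1}/S_{I_2}$. This operator is affiliated with $\A(I)$. It satisfies $Z_I\za S_{I_1}$ and $Z_I\za S_{I_2}$, and so $Z_I\za S_I$.

\begin{lem}\label{scalar}
Let $J>I$ be adjacent. If $a\in\B(I)$ commutes with $\V(I\cup J)$, then $a$ is a scalar.
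\end{lem}
\dow
The algebra $\B(I\cup J)\cap\V(I\cup J)'$ is $\beta$-invariant, its fixed points are scalars, and it contains the group of eigenoperators $S_{I\cup J}^{it}$. By Landstad's theorem \cite{Lan} it is generated by this group. So $a$ commutes with $S_I+S_J$. It also commutes with $Z_J^{it}\in\A(J)$, and hence with $\lambda S_I+S_J$ for all $\lambda>0$. Letting $\lambda\to0$, we see that it commutes with $S_J$. By (S3) it is fixed by $\beta$, and Lemma \ref{cyc} applies.
\qed

An increasing diffeomorphism $\R\to\Lambda$ agrees on each bounded interval with a compactly supported one. It therefore identifies the nets $\V\subset\A$ on $\R$ with their restrictions to $\Lambda$. We use it to transport $\B(I)$, $\beta$ and $S_I$ to all bounded intervals of $\R$. From now on $\B(I)$ is an abstract von Neumann algebra containing $\V(I)$. Elements of $\V(I)\te B(L)$ act on $H\te L$ through the vacuum representation.

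\section{Representation theorem}
\label{ost}

\begin{defi}[Frame]
A frame over $I$ for a triple $L$ is a unitary $u\in\B(I)\te B(L)$ such that
\[ (\beta_t\te\id)(u)=uK^{it},\qquad u\,(S_IK+E)\,u^*=S_I .\]
\end{defi}
Every triple has the {\em standard frame}
\begin{equation}\label{std}
u=e^{-\frac i\hb\log Z_I\te\log(K+E)}\ e^{\frac i\hb\log S_I\te\log K}.
\end{equation}
Indeed, the right factor turns $S_IK+E$ into $S_I(K+E)$, and the left factor turns this into $S_I$. The standard frame does not involve $F$. By (S3), every frame over $I$ satisfies
\begin{equation}\label{out}
u^*S_Ju=S_JK\quad(J>I),\qquad u^*S_Ju=S_JK^{-1}\quad(J<I).
\end{equation}

For $J\supset I$ let $J_-$ and $J_+$ be the parts of $J$ to the left and to the right of $I$. With $S_\emptyset=0$, define
\[ u_J=u\,g(S_{J_-}\te F).\]

\begin{lem}\label{frames}
{\rm(a)} $u_J$ is a frame over $J$, and $(u_J)_{\tilde J}=u_{\tilde J}$ for $\tilde J\supset J$.

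{\rm(b)} $u_J$ commutes with $\V(O)$ for every interval $O\subset J\setminus I$.

{\rm(c)} Let $u,u'$ be frames over $J$ for $L,L'$, let $s:L\to L'$ be a morphism and let $a\in\V(J)$. Then $u'(a\te s)u^*\in\V(J)\te B(L,L')$.
\end{lem}
\dow
(a) The first condition holds because $K^{-1}\za F$. Write
\[ S_JK+E=S_{J_+}K+S_IK+(E+S_{J_-}K).\]
By (\ref{dr}), $\Ad g(S_{J_-}F)$ turns the bracket into $E+S_{J_-}K^{-1}$. It fixes the other two terms. By (\ref{out}), $\Ad u$ turns the result into $S_{J_+}+S_I+S_{J_-}=S_J$. Transitivity follows from (\ref{exp}) and (S4).

(b) This follows from (S1) and (S2).

(c) The operator is fixed by $\beta\te\id$ and commutes with $S_J\te1$. Apply (S1) and Proposition \ref{ker} to its slices.
\qed

\begin{stw}\label{functor}
For a triple $L$ with a frame $u$ over $I_0$ there is a unique representation $\pi=\Pi(L)$ of $\V$ on $H\te L$ which is localized in $I_0$ and satisfies
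\begin{equation}\label{formula}
\pi_J(a)=u\,g(S_{J_-}\te F)\,(a\te1)\,g(S_{J_-}\te F)^*\,u^*\qquad(J\supset I_0,\ a\in\V(J)).
\end{equation}
\end{stw}
\dow
Given an arc $O$, choose a bounded interval $I$ disjoint from $O$ and a frame $u'$ over $I$. For $J\supset I\cup I_0$ put $w=u_J(u'_J)^*$. By Lemma \ref{frames} it does not depend on $J$ and belongs to $\V(J)\te B(L)$. Define
\begin{equation}\label{piO}
\pi_O(a)=w(a\te1)w^*\qquad(a\in\V(O)).
\end{equation}
Two choices $(I_1,u^1)$ and $(I_2,u^2)$ differ by the unitary $u^1_J(u^2_J)^*$, where $J$ is the convex hull of $I_1\cup I_2$. This unitary commutes with $\V(O)$. If $O\cap J=\emptyset$, this holds by locality. Otherwise $O$ lies between $I_1$ and $I_2$, and Lemma \ref{frames}(b) applies. So $\pi_O$ is well defined and compatible with inclusions of arcs. For $O=I_0'$ we may take $u'=u$, so $\pi$ is localized in $I_0$. For bounded $O$, Lemma \ref{frames}(b) gives (\ref{formula}). Uniqueness follows from additivity.
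\qed

For a morphism $s:L\to L'$ put $\Pi(s)=u'(1\te s)u^*$. It equals $u'_J(1\te s)u_J^*$ for all $J\supset I_0$, so it is an intertwiner. Thus $\Pi$ is a $*$-functor. Taking $s=1$ shows that a change of frame changes $\Pi(L)$ by a canonical unitary.

\begin{stw}\label{ff}
The functor $\Pi$ is fully faithful.
\end{stw}
\dow
Faithfulness is clear. Let $t$ intertwine $\Pi(L)$ and $\Pi(L')$. By Haag duality $t\in\V(I_0)\te B(L,L')$. For $J\supset I_0$ the operator $s_J=(u'_J)^*t\,u_J$ lies in $\B(J)\te B(L,L')$ and commutes with $\V(J)$. It does not change when $J$ is enlarged to the right. By Lemma \ref{scalar}, $s_J\in1\te B(L,L')$. Put $s=s_{I_0}$.

Since $t$ is fixed by $\beta\te\id$, the operator $s$ intertwines $K$ and $K'$. Since $t$ commutes with $S_{I_0}$, it intertwines $S_{I_0}K+E$ and $S_{I_0}K'+E'$. By (S2) the spectral measure of each $S_I$ is equivalent to Lebesgue measure on $(0,\infty)$. So $s$ intertwines $\lambda K+E$ and $\lambda K'+E'$ for almost every $\lambda$, and $\lambda\to0$ shows that it intertwines $E$ and $E'$.

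In the same way, if $J_-\neq\emptyset$, then $s_J=g(\lambda F')^*s\,g(\lambda F)$ for all $\lambda>0$. Letting $\lambda\to0$ gives $s_J=s$. The functions $r\mapsto g(\lambda r)$ separate the points of $[0,\infty)$, so $s$ intertwines $F$ and $F'$. Thus $t=\Pi(s)$.
\qed

\begin{stw}\label{weight}
For $p\in\Sigma$ we have $\Pi(P_p)\simeq\pi_h$ with $h=Q^2/4+p^2$.
\end{stw}
\dow
The representation $\pi^p=\Pi(P_p)$ is irreducible by Propositions \ref{Pp} and \ref{ff}. Let $h(p)$ be its lowest weight. We use standard frames throughout, so all $\pi^p$ act on the same space and the frames do not depend on $p$. Write $U_p$ for $U_{\pi^p}$.

{\em Analyticity.} By (\ref{four}) each operator $w$ in (\ref{piO}) extends to an invertible norm holomorphic function of $p$ in the strip $|{\rm Im}\,p|<Q/2$. By (V1) the same is true of $U_p(z)$ for every $z\in\cal G$. In particular $\vartheta(p)=e^{2\pi ih(p)}$ extends holomorphically to the strip. Moreover
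\begin{equation}\label{cauchy}
e^{-L_0}=\frac1\pi\int_\R\frac{e^{itL_0}}{1+t^2}\,dt
\end{equation}
is norm continuous in $p\in\Sigma$, by dominated convergence. Its norm is $e^{-h(p)}$, so $h$ is continuous on $\Sigma$.

{\em The half turn.} Let $z\in\cal G$ be the rotation by $-\pi$. It acts as $x\mapsto-1/x$ and moves the left endpoint $1$ of $I_0$ through $0$ to $-1$. Write $z=\gamma z'$, where $\gamma$ is compactly supported in $\R$ and agrees with $z$ near $1$. Then $z'$ is supported in an arc avoiding the point $1$. Such an arc is covered by $(1,3)$ and $I_0'$, and on these two arcs $\pi^p$ does not depend on $p$. So $U_p(z')$ does not depend on $p$.

Choose $J\supset I_0$ containing the support of $\gamma$, with left endpoint $d<-1$. By (\ref{formula}), (S2), (S4) and (\ref{exp}),
\begin{align*}
\pi^p_J(U(\gamma))&=u\,g(S_{(d,1)}F_p)\,g(S_{(d,-1)}F_p)^*\,U(\gamma)\,u^*\\
&=u\,g(S_{(-1,1)}F_p)\,U(\gamma)\,u^* .
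\end{align*}
By (\ref{four}) we get $U_p(z)=M_pU_0(z)$, where $M_p$ is unitarily conjugate to $(G_p/G_0)(S_{(-1,1)}\te E^{-1})$. Let $0<p<1$ and $s=2\pi bp$. Since $\hb\psi''$ increases from $0$ to $1$, the function $\psi(x+s)+\psi(x-s)-2\psi(x)$ increases from $0$ to $s^2/\hb=2\pi p^2$. Hence
\[ {\rm Sp}\,M_p=\{e^{-i\tau}:0\leq\tau\leq2\pi p^2\},\]
which is a proper arc. The identities $U_p(z)^2=\vartheta(p)^{-1}$ and $U_0(z)^2=\vartheta(0)^{-1}$ give
\[ M_p=\frac{\vartheta(0)}{\vartheta(p)}\ U_0(z)M_p^*U_0(z)^* .\]
Comparing spectra we find $\vartheta(p)=\vartheta(0)e^{2\pi ip^2}$. By analyticity this holds in the whole strip. Since $h$ is continuous and $\Sigma$ is connected, $h(p)=h(0)+p^2$ on $\Sigma$.

{\em The constant.} Let $p\to iQ/2$. Each $w$ in (\ref{piO}) is a product of the factors in (\ref{std}), of operators $g(S_I\te F_p)$ and of their adjoints. By Lemma \ref{almost} and dominated convergence in the first leg, $\|(w-1)(\eta\te\zeta_p)\|\to0$ for every vector $\eta$ of a normal representation of $\B(J)$. Normal states of $\V(J)$ extend normally to $\B(J)$, so the same holds for $\eta\in H$. Hence
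\[ \|\pi^p_O(a)(\eta\te\zeta_p)-a\eta\te\zeta_p\|\to0\qquad(a\in\V(O),\ \eta\in H).\]
By (V1) the expectation of $e^{itL_0}$ in $\Omega\te\zeta_p$ tends to $1$ for each $t$. By (\ref{cauchy}), $h(p)\to0$. Thus $h(0)=Q^2/4$.
\qed

We can now prove the main result.

\begin{tw}\label{main}
Let $0<b<1$ and $c=1+6(b+b^{-1})^2$. Formula {\rm(\ref{formula})} defines a unitary equivalence of braided tensor categories
\[ \Pi:\ \Rep\SL\longrightarrow\Rep{\rm Vir}_c ,\]
where the braiding of triples is the flip composed with
\[ R=e^{\frac i\hb\log K_1\te\log K_2}\,g(F_1\te E_2).\]
It preserves direct integrals, sends the trivial triple to the vacuum, and sends $P_p$ to $\pi_h$ with $h=\frac{c-1}{24}+p^2$.
\end{tw}
\dow
Full faithfulness and the image of $P_p$ were found in Propositions \ref{ff} and \ref{weight}. The trivial triple has the frame $1$ and gives the vacuum. Standard frames of a direct integral are decomposable, so $\Pi$ preserves direct integrals.

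{\em Every representation is in the image.} By (V2) we have $\pi=\int^\oplus\pi^x\,d\nu(x)$ with $\pi^x\simeq\pi_{h(x)}$. The function $h(x)$ is measurable by (\ref{cauchy}). Let $L_x$ be the trivial triple if $h(x)=0$, and otherwise let $L_x=P_p$ with $p^2=h(x)-Q^2/4$. Then $\Pi(L_x)\simeq\pi^x$ for almost all $x$. Measurable fields of representations which are equivalent almost everywhere have equivalent integrals \cite[Theorem IV.8.28]{Tak}. We apply this to a countable generating family of local operators and get $\pi\simeq\Pi(\int^\oplus L_x\,d\nu(x))$.

{\em Tensor products.} Let $u_1,u_2$ be frames over $I$ for $L_1,L_2$. Then $u_1u_2$ is a frame for $L_1\te L_2$. The first condition is clear, and
\[ u_2^*u_1^*S_Iu_1u_2=u_2^*(S_IK_1+E_1)u_2=S_IK_1K_2+K_1E_2+E_1 .\]
By (\ref{out}) and (\ref{exp}),
\[ (u_1)_J(u_2)_J=u_1u_2\,g(S_{J_-}F_1K_2^{-1})\,g(S_{J_-}F_2)=(u_1u_2)_J .\]
With this frame, therefore, $\Pi(L_1\te L_2)=\Pi(L_1)\boxtimes\Pi(L_2)$. The product of $\Pi(s_1)$ and $\Pi(s_2)$ is
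\[ u_1's_1u_1^*\cdot u_1(u_2's_2u_2^*)u_1^*=\Pi(s_1\te s_2).\]
Multiplication of frames is associative. So $\Pi$ is a strict tensor functor on the category of triples with a frame. Forgetting the frame is a strict tensor equivalence of that category with $\Rep\SL$.

{\em Braiding.} By naturality we may use any frames. Let $I_1>I_2$ be the halves of $I_0$, let $u_j$ be the standard frame of $L_j$ over $I_j$, and write $S=S_{I_2}$. The corresponding frames over $I_0$ are $u_1'=u_1g(SF_1)$ and $u_2$. The representation $\Pi(L_j)$ is then localized in $I_j$, so the braiding is the flip. Its preimage under $\Pi$ is the flip composed with $(u_2u_1')^*u_1'u_2$.

Put $\Gamma=e^{\frac i\hb\log K_1\te\log K_2}$. The left factor of $u_1$ in (\ref{std}) commutes with $u_2$. By (S3) the right factor conjugates $u_2$ to $u_2\Gamma$. Hence $u_1u_2=u_2u_1\Gamma$, and
\begin{align*}
(u_2u_1')^*u_1'u_2&=g(SF_1)^*\,\Gamma\,g\big(F_1(SK_2+E_2)\big)\\
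&=g(SF_1)^*\,\Gamma\,g(SF_1K_2)\,g(F_1E_2)=\Gamma\,g(F_1E_2)=R .
\end{align*}
Here we used (\ref{exp}) and $\Gamma F_1K_2\Gamma^*=F_1$. Since $\Pi$ is a fully faithful tensor functor, this also proves that $R$ defines a braiding of $\Rep\SL$.
\qed

The operator $R$ is Faddeev's $R$-matrix \cite{Fad}. Theorem \ref{main} and (V2) give the classification conjectured in \cite{Maz}, for $0<b<1$.

\begin{fakt}
Up to equivalence, the irreducible unitary representations of $\SL$ are the trivial one and the $P_p$ with $p\in[0,\infty)\cup i(0,Q/2)$. They are pairwise inequivalent, and every unitary representation is a direct integral of them.
\end{fakt}

In the other direction we obtain the following. Part (b) was conjectured by Rehren \cite{Reh} and proven by Carpi \cite{Car} for $h\geq(c-1)/24$. Part (c) confirms, for $c>25$, a possibility raised by Weiner \cite{Wei2}.

\begin{fakt}\label{fus}
Let $c>25$.

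{\rm(a)} If $h_1>0$ and $h_2\geq(c-1)/24$, then $\pi_{h_1}\boxtimes\pi_{h_2}\simeq\int^\oplus_{h\geq(c-1)/24}\pi_h\,dh$.

{\rm(b)} Every $\pi_h$ with $h>0$ has infinite statistical dimension.

{\rm(c)} All $\pi_h$ with $h>0$ become equivalent on the circle with one point removed.
\end{fakt}
\dow
Part (a) follows from Proposition \ref{PT}. For (b), the operator $E$ of $P_p\te L$ is strictly positive for every triple $L$. So $\pi_h\boxtimes\pi$ never contains the vacuum, whereas it would for the conjugate $\pi$ of a sector of finite dimension. For (c), we saw in the proof of Proposition \ref{weight} that $\pi^p_O$ does not depend on $p$ when $1\notin O$.
\qed

\end{document}
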